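# A short proof of Kaimanovich's entropy, ray and strip criteria

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a self-contained proof of Kaimanovich's conditional entropy criterion for the Poisson boundary, and of his ray and strip criteria. The direction used to identify boundaries reduces to the chain rule for conditional probabilities and Birkhoff's theorem. It needs no Shannon theorem, no 0–2 law and no finiteness of entropy. As a consequence, Kaimanovich's identification theorems for groups with hyperbolic properties hold when the step distribution has finite entropy *or* a finite logarithmic moment.

## 1. Introduction

### Notation

Let $\mu$ be any probability measure on a countable group $G$ with identity $e$, and let $\mu_n$ be its $n$-th convolution power. Let $(h_i)_{i\in\mathbb Z}$ be independent with law $\mu$, and let $U$ be the Bernoulli shift, $h_i\circ U=h_{i+1}$. Put
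$$x_0=e,\qquad x_n=x_{n-1}h_n\quad(n\in\mathbb Z),\qquad w_n=(h_1,\dots,h_n)\quad(n\ge0).$$

A *$\mu$-boundary* is a $G$-space $B$ with a measurable, equivariant, time-shift-invariant map $\Pi$ from the path space to $B$. Write $b=\Pi(x_0,x_1,\dots)$ for the boundary point, and $\mathbf P^b$ for the conditional law of the walk given $b$.

The *Poisson boundary* is the $\mu$-boundary whose point $\gamma$ generates all shift-invariant events. Thus $b$ is a function of $\gamma$. The boundary $B$ is *maximal* if $\sigma(b)=\sigma(\gamma)$ up to null sets.

For a discrete random variable $X$, let $I(X\mid Y)$ be $-\log\mathbf P(X=a\mid Y)$ evaluated at $a=X$. It is nonnegative and a.s. finite. Its expectation, which may be infinite, is the entropy $H(X\mid Y)$. The chain rule holds pointwise:
$$I(X,X'\mid Y)=I(X\mid Y)+I(X'\mid X,Y).$$
Set
$$J_n=I(x_n\mid b),\qquad f=I(h_1\mid b)-I(h_1\mid\gamma).$$

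### The main theorem

**Theorem 1.** *The expectation $\Delta=\mathbf Ef$ exists in $[0,\infty]$, and:*

* **(a)** *$B$ is maximal if and only if $\Delta=0$.*
* **(b)** *$\liminf J_n/n\ge\Delta$ almost surely.*
* **(c)** *If $H(h_1\mid b)<\infty$, in particular if $H(\mu)<\infty$, then for almost every $b$ we have $J_n/n\to\Delta$ both $\mathbf P^b$-a.s. and in $L^1(\mathbf P^b)$.*

Part (c) says that almost every conditional walk has asymptotic entropy $\Delta$ in the sense of [K, Definition 4.4]. So (a) and (c) contain the main theorem of [K], Theorem 4.6: *if $H(\mu)<\infty$, a $\mu$-boundary is maximal if and only if almost all conditional walks have asymptotic entropy zero.* They also contain [K, Theorem 4.5].

### Previous work

The proof in [K, §§3–4] describes the conditional walks as Doob transforms and applies Rokhlin's entropy theory. It then imports two results of Derriennic [De80] and Kaimanovich–Vershik [KV]:

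* the Shannon theorem for random walks, proved with Kingman's subadditive ergodic theorem;
* the formula $H(h_1\mid\gamma)=H(\mu)-\lim H(\mu_n)/n$, which rests on the 0–2 law [De76].

Lyons and Peres give a textbook treatment [LP16, Theorem 14.35, Corollary 14.36] and a more flexible criterion [LP21], which they deduce from the conditional Shannon theorem. Both assume finite entropy. Forghani and Tiozzo [FT] prove the averaged form of the criterion assuming only $H(h_1\mid b)<\infty$.

Kaimanovich identified the Poisson boundary for four classes of groups, assuming both finite entropy and a finite logarithmic moment. Chawla, Forghani, Frisch and Tiozzo removed the moment condition for generating measures on hyperbolic and acylindrically hyperbolic groups [CFFT1], and on Zariski-dense discrete subgroups of semisimple groups [CFFT2]. A logarithmic moment alone was known to suffice on free *semigroups*; see [FT], which credits Forghani and Kaimanovich. Some hypothesis is needed even on free groups [CF].

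### What is new

The simplification is to compare $b$ with $\gamma$ *pointwise*, before taking any expectation or limit. The term that requires the classical entropy theory is the same for both boundaries, so it cancels.

1. Parts (a) and (b) take under a page (§2). They use only the chain rule, the inequality $\log t\le t-1$ and Birkhoff's theorem.
2. These two parts alone give the ray and strip criteria (§4), now **without the finite entropy hypothesis**.
3. The four identification theorems hold under a logarithmic moment alone (§5).

To my knowledge, items 2 and 3 are new, the latter even for free groups.

Part (c) is needed only for the converse direction of the criterion. Its proof (§3) follows classical lines, but quotes no result about random walks and does not use Kingman's theorem. The only substantial theorems quoted in §§2–4 are martingale convergence and the ergodic theorems of Birkhoff and Hopf.

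Section 5 also gives a short proof of the identification theorems under finite entropy alone. It uses the "pin-down" idea of [CFFT1, CFFT2], with stationarity in place of the pivot theory of [CFFT1].

## 2. Proof of Theorem 1(a) and (b)

Equivariance and shift invariance give
$$b=x_n\cdot(b\circ U^n).\tag{1}$$
So once $x_n$ is known, knowing $b$ is the same as knowing $b\circ U^n$. The latter is a function of $h_{n+1},h_{n+2},\dots$, which are independent of $w_n$. This has two consequences. First, $I(w_n\mid x_n,b)=I(w_n\mid x_n)$. Second, for every integrable function $\phi$ of $(h_1,h_2,\dots)$,
$$\mathbf E[\phi\circ U^n\mid w_n,b]=\mathbf E[\phi\circ U^n\mid x_n,b]=\mathbf E[\phi\mid b]\circ U^n.\tag{2}$$
In particular, $I(h_{i+1}\mid w_i,b)=I(h_1\mid b)\circ U^i$.

Expand $I(w_n\mid b)$ by the chain rule in two ways: by revealing $x_n$ first, and by revealing one increment at a time. We get
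$$I(x_n\mid b)+I(w_n\mid x_n)=I(w_n\mid b)=\sum_{i=0}^{n-1}I(h_1\mid b)\circ U^i.\tag{3}$$
This is a form of the telescoping identity [K, (4.1)]. It also holds with $\gamma$ in place of $b$, and $I(w_n\mid x_n)$ does not depend on the boundary. Subtracting the two versions gives the key inequality
$$J_n\ \ge\ I(x_n\mid b)-I(x_n\mid\gamma)\ =\ \sum_{i=0}^{n-1}f\circ U^i.\tag{4}$$

Put $p(g)=\mathbf P(h_1=g\mid b)$ and $q(g)=\mathbf P(h_1=g\mid\gamma)$. Both are functions of $\gamma$, so
$$\mathbf E[\exp(-f)\mid\gamma]=\sum_{g:\,q(g)>0}q(g)\,\frac{p(g)}{q(g)}\le1.$$
Now $f\ge1-\exp(-f)$, with equality only where $f=0$. Hence $\Delta=\mathbf Ef$ exists in $[0,\infty]$, and $\Delta=0$ if and only if $f=0$ a.s.

Birkhoff's theorem applied to (4) proves (b). If $\Delta=\infty$, first truncate $f$ from above.

For (a), maximality clearly gives $f=0$. Conversely, suppose $f=0$ a.s. By (3), $I(w_n\mid b)=I(w_n\mid\gamma)$ a.s. So the conditional laws of $w_n$ given $b$ and given $\gamma$ agree on the support of the second. Both have total mass one, so they are equal. As $n$ is arbitrary, $\mathbf P(A\mid b)=\mathbf P(A\mid\gamma)$ for every event $A$ of the forward walk. For $A\in\sigma(\gamma)$ this reads $\mathbf 1_A=\mathbf P(A\mid b)$. Hence $B$ is maximal. ∎

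## 3. Proof of Theorem 1(c)

We need one classical fact [De76, KV], for which we give a direct proof.

**Lemma 2.** *The tail $\sigma$-field $\bigcap_k\sigma(x_k,x_{k+1},\dots)$ equals $\sigma(\gamma)$ up to null sets.*

*Proof.* Suppose $\mu_r(g)>0$ and $\mu_s(g)>0$, where $r,s\ge1$. Fix a word $u$ with product $g$ and $\mathbf P(w_r=u)>0$. By the ergodic theorem,
$$Z_k=\frac{\#\{0\le i\le k:\ w_r\circ U^i=u\}}{(k+1)\,\mathbf P(w_r=u)}\longrightarrow1\quad\text{in }L^1.$$
Moreover $\mathbf E[Z_k\mathbf 1_{\{x_{k+r}=y\}}]=\theta_k(y)$, where
$$\theta_k=\frac1{k+1}\sum_{i=0}^k\mu_i*\delta_g*\mu_{k-i}.$$
So $\|\mu_{k+r}-\theta_k\|_1\le\mathbf E|Z_k-1|\to0$. The same holds with $s$ in place of $r$, whence $\|\mu_{k+r}-\mu_{k+s}\|_1\to0$.

Let $A$ be a tail event. By the Markov property, $\mathbf P(A\mid w_n)=\psi_n(x_n)$ for some $\psi_n:G\to[0,1]$. For $g,r,s$ as above,
$$\psi_r(g)-\psi_s(g)=\sum_y\big(\mu_{k+s}(y)-\mu_{k+r}(y)\big)\psi_{k+r+s}(gy)\xrightarrow[k\to\infty]{}0.$$
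So a single function $\psi$ satisfies $\psi(x_n)=\mathbf P(A\mid w_n)$ for all $n\ge1$. By martingale convergence, $A$ agrees a.s. with the shift-invariant event $\{\psi(x_n)\to1\}$. Conversely, shift-invariant events are tail events. ∎

Assume now that $H(h_1\mid b)<\infty$.

**Convergence of the means.** The chain rule gives
$$H(w_n\mid x_n)=\sum_{i=0}^{n-1}H(h_{i+1}\mid w_i,x_n)=\sum_{k=1}^nH(h_1\mid x_k).$$
Taking expectations in (3), we obtain
$$\mathbf EJ_n=\sum_{k=1}^n\big(H(h_1\mid b)-H(h_1\mid x_k)\big).$$
Let $\varphi(t)=-t\log t$. The increments after time $k$ are independent of $w_k$, so
$$H(h_1\mid x_k)=\sum_g\mathbf E\,\varphi\big(\mathbf P(h_1=g\mid x_k,x_{k+1},\dots)\big).$$
By reverse martingale convergence and Lemma 2, the $g$-th term tends to $\mathbf E\varphi(q(g))$. By Jensen's inequality it is at most $\mathbf E\varphi(p(g))$, which is summable in $g$. Hence $H(h_1\mid x_k)\to H(h_1\mid\gamma)$, and $\mathbf EJ_n/n\to\Delta$.

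**Almost sure convergence.** By the chain rule and (2),
$$J_{n+m}\le I(x_n,\,x_m\circ U^n\mid b)=J_n+J_m\circ U^n.$$
Fix $m$ and write $n=r+km$ with $1\le r\le m$. Then
$$J_n\le J_r+\sum_{j=0}^{k-1}J_m\circ U^{r+jm}.\tag{5}$$
Since $U^m$ is ergodic, for each $r$ the sum divided by $k$ tends to $\mathbf EJ_m$, a.s. and in $L^1$. Thus $\limsup J_n/n\le\mathbf EJ_m/m$. Letting $m\to\infty$ and using (b) gives $J_n/n\to\Delta$ a.s. This then holds $\mathbf P^b$-a.s. for almost every $b$.

**Convergence in $L^1(\mathbf P^b)$.** We use Hopf's ergodic theorem [Ho]: if a positive linear operator on $L^1$ of a probability space preserves constants and integrals, then the Cesàro averages of its powers, applied to any $L^1$ function, converge a.s.

The operator $Q\phi=\mathbf E[\phi\circ U\mid b]$, acting on functions of $(h_1,h_2,\dots)$, is of this kind. By (2), $Q\phi=Q(\mathbf E[\phi\mid b])$. By induction, $Q^n\phi=\mathbf E[\phi\circ U^n\mid b]$ for $n\ge1$.

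Condition (5) on $b$. By Hopf's theorem for $Q^m$, the conditioned sum divided by $k$ converges a.s. Its limit is $\mathbf EJ_m$, by the $L^1$ convergence noted above. Letting $m\to\infty$ gives $\limsup\mathbf E[J_n/n\mid b]\le\Delta$ a.s. Finally,
$$|J_n/n-\Delta|=(J_n/n-\Delta)+2(\Delta-J_n/n)^+.$$
The last term is bounded and tends to $0$ a.s. So the $\mathbf P^b$-expectation of the left side tends to $0$ for almost every $b$. ∎

This completes the proof of the main theorem. Nothing below uses §3.

## 4. The ray and strip criteria

**Corollary 3.** *Let $\eta$ be a random element independent of $(h_i)_{i\ge1}$. Suppose that for every $\varepsilon>0$ there are sets $A_n\subset G$, depending measurably on $(b,\eta)$, such that:*

* *almost surely, $\#A_n\le\exp(\varepsilon n)$ for all large $n$;*
* *with positive probability, $x_n\in A_n$ for infinitely many $n$.*

*Then $B$ is maximal. The second condition holds whenever $\limsup\mathbf P(x_n\in A_n)>0$.*

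*Proof* (compare [LP21, §2]). If $B$ is not maximal, choose $\varepsilon$ with $0<2\varepsilon<\Delta$. The law of $x_n$ given $(b,\eta)$ is its law given $b$. Summing this law over $A_n$ gives
$$\mathbf P\big(x_n\in A_n,\ \#A_n\le\exp(\varepsilon n),\ J_n\ge2\varepsilon n\big)\le\exp(-\varepsilon n).$$
By Borel–Cantelli and Theorem 1(b), almost surely $x_n\in A_n$ only finitely often. This is a contradiction. ∎

A *gauge* is an increasing sequence $\mathcal G=(\mathcal G_k)_{k\ge1}$ of sets exhausting $G$. Put $|g|_{\mathcal G}=\min\{k:g\in\mathcal G_k\}$. The next two theorems are [K, Theorems 5.5 and 6.4] with the entropy hypothesis deleted.

**Theorem 4 (ray criterion).** *Suppose that $\#\mathcal G_k\le\exp(Ck)$ for some $C>0$ and all $k$. Suppose that measurable maps $\pi_n:B\to G$ satisfy $|\pi_n(b)^{-1}x_n|_{\mathcal G}=o(n)$ a.s. Then $B$ is maximal.*

*Proof.* Apply Corollary 3 with $A_n=\pi_n(b)\,\mathcal G_{\lfloor\varepsilon n/C\rfloor}$ for large $n$. ∎

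The backward path $(x_0,x_{-1},\dots)$ is a random walk with step law $\check\mu(g)=\mu(g^{-1})$, independent of the forward walk. Let $b_-$ be its point in a $\check\mu$-boundary $B_-$.

A *strip* is a set $S=S(b_-,b)\subset G$ depending measurably and equivariantly on $(b_-,b)$. Equation (1) also holds for $b_-$, so $S=x_n\cdot(S\circ U^n)$. Hence, for every $F\subset G$,
$$\{x_n\in SF\}=U^{-n}\{e\in SF\}.\tag{6}$$

**Theorem 5 (strip criterion).** *Let $S$ be an a.s. nonempty strip, $\mathcal G$ a gauge, and $(x_n')$ an independent copy of the walk. Suppose that for every $g\in G$ and almost every $(b_-,b)$,*
$$\tfrac1n\log^+\#\big(Sg\cap\mathcal G_{|x'_n|_{\mathcal G}}\big)\to0\quad\text{in probability.}\tag{7}$$
*Then $B$ is maximal. If $|g^{-1}|_{\mathcal G}=|g|_{\mathcal G}$ for all $g$, then $B_-$ is maximal too.*

*Proof.* Choose $g$ with $c=\mathbf P(e\in Sg)>0$. As in [K], let $K_n\ge1$ be the least integer with $\mathbf P(|x_n|_{\mathcal G}>K_n)\le c/2$. Put $A_n=Sg\cap\mathcal G_{K_n}$.

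By (6), $\mathbf P(x_n\in A_n)\ge c/2$. By minimality, $\mathbf P(|x_n'|_{\mathcal G}\ge K_n)>c/2$, so (7) forces $\log^+\#A_n=o(n)$ a.s. Apply Corollary 3 with $\eta=b_-$.

For the last claim, reverse time: $x_{-n}$ has the law of $x_n^{-1}$. ∎

*Remark.* The introduction of [K] states the criterion for balls of a word metric, assuming (7) only for $g=e$. This version also follows, because Corollary 3 needs only a subsequence of times. Keep $g$, $K_n$ and $A_n$ as above.

* If $K_n+|g|\le K_{2n}$ infinitely often, then along those $n$ the bound $\#A_n\le\#(S\cap\mathcal G_{K_{2n}})$ is subexponential.
* Otherwise $K_{2^j}=O(j)$, and along $n=2^j$ the bound $\#A_n\le\#\mathcal G_{K_n}$ is polynomial.

## 5. Groups with hyperbolic properties

Let $G$ act by isometries on a metric space $X$ with base point $o$, and put $|g|=\operatorname{dist}(o,go)$. We assume the action is *proper*, meaning that each set $\{g:|g|\le r\}$ is finite. Write $\operatorname{gr}\mu$ and $\operatorname{sgr}\mu$ for the group and the semigroup generated by the support of $\mu$. Consider four settings.

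1. $X$ is a proper geodesic hyperbolic space, such as the Cayley graph of a hyperbolic group, and $\partial X$ is its Gromov boundary. The group $\operatorname{gr}\mu$ is infinite and has no finite orbit in $\partial X$.
2. $X$ is the Cayley graph of a finitely generated group $G$ with infinitely many ends, and $\partial X$ is its space of ends. The group $\operatorname{gr}\mu$ has no finite orbit in $\partial X$.
3. $X$ is the universal cover of a compact nonpositively curved rank one manifold $M$ of dimension at least two, and $\partial X$ is its sphere at infinity. Here $G=\pi_1(M)=\operatorname{sgr}\mu$.
4. $X$ is the symmetric space of a connected semisimple Lie group $L$ with finite centre, $\partial X$ is the Furstenberg boundary, and $G\subset L$ is discrete. Every positive root tends to infinity on the Cartan projections of some one sequence in $\operatorname{sgr}\mu$. No conjugate of $\operatorname{gr}\mu$ lies in finitely many left translates of non-open Bruhat cells.

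**Theorem 6.** *In each setting, $x_no$ converges a.s. to a point of $\partial X$. If*
$$H(\mu)<\infty\qquad\text{or}\qquad\sum_g\mu(g)\log(1+|g|)<\infty,\tag{8}$$
*then $\partial X$ with the hitting measure is the Poisson boundary.*

Theorems 7.7, 8.4, 9.2 and 10.7 of [K] assume both conditions in (8). The second does not imply the first. For example, on a nonabelian free group, spread mass proportional to $k^{-2}$ uniformly over any $2^k$ elements of length $k$, for each $k\ge1$.

### 5.1. Strips along flats

By a *flat* we mean a bi-infinite geodesic in settings 1–3, and a maximal flat in setting 4. Let $d$ be its dimension.

**Proposition 7.** *Let $S$ be a strip that is nonempty with positive probability. Suppose that, for some constant $R$, the set $So$ a.s. lies within distance $R$ of a flat. If (8) holds, then $B$ is maximal.*

*Proof.* The event $\{S\ne\varnothing\}$ is $U$-invariant, so it has probability one. Hence $\mathbf P(e\in SF)\to1$ as the finite set $F$ increases to $G$.

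Fix a finite $F$ with $\mathbf P(e\in SF)>0$, and put $R'=R+\max_{g\in F}|g|$. Identify the flat with $\mathbb R^d$. For each $x\in SF$, choose a point $t(x)$ of the flat within distance $R'$ of $xo$. The map $t$ is used only to bound cardinalities, so it need not be chosen measurably. It has two properties.

**(i)** *A ball of radius $r$ in $\mathbb R^d$ contains $t(x)$ for at most $C(1+r)^d$ elements $x\in SF$, where $C$ is nonrandom.*

Indeed, if $t(x)$ and $t(y)$ lie in one unit ball, then $|x^{-1}y|\le2R'+2$. Cover the ball by unit balls and use properness.

**(ii)** *For each $g\in G$ there is a set $V(g)$ of at most $m$ vectors of length $|g|$, with $m$ depending only on $X$, such that $t(y)-t(x)$ is within $2R'$ of $V(x^{-1}y)$ for all $x,y\in SF$.*

For a geodesic, take $V(g)=\{\pm|g|\}$. A maximal flat can be parametrized as $a\mapsto\ell\exp(a)o$, with $\ell\in L$ fixed and $a$ in a Cartan subspace. Take for $V(g)$ the Weyl group orbit of the Cartan projection of $g$. Then (ii) holds because the Weyl-chamber-valued distance is $L$-invariant and 1-Lipschitz in each variable (see [Kas, Lemma 2.3]).

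**Finite logarithmic moment.** By Borel–Cantelli, $\log(1+|h_n|)=o(n)$ a.s. Since $|x_n|\le n\max_{1\le i\le n}|h_i|$, also $\log(1+|x_n|)=o(n)$. Put
$$A_n=\{x\in SF:\ |x|\le\exp(\varepsilon n/(2d))\}.$$
By (i), $\#A_n=O(\exp(\varepsilon n/2))$. By (6), $\mathbf P(x_n\in A_n)\to\mathbf P(e\in SF)>0$. Corollary 3 applies.

**Finite entropy.** Call step $i$ *good* if $h_i\in F$ and $x_{i-1},x_i\in SF$, and *bad* otherwise. Let $Y_i=*$ for a good step and $Y_i=h_i$ for a bad step. By (6), the sequence $(Y_i)$ is stationary.

As $F\uparrow G$, the probability $\beta$ of a bad step tends to $0$. So does $H(Y_1)$, by dominated convergence. Indeed, each term of the entropy sum tends to $0$, and the term for $g$ is at most $-\mu(g)\log\mu(g)$ whenever $\mu(g)\le1/3$.

Fix $b_-$, $b$ and $Y_1,\dots,Y_n$, and let $k$ be the number of bad steps. We claim that $x_n$ has at most $C'm^kn^d$ possible values, where $C'$ is nonrandom and independent of $n$.

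If all steps are bad, then $x_n$ is known. Otherwise, let the first good step start at time $i$ and the last good step end at time $j$. Then $x_i$ and $x_j^{-1}x_n$ are known. Between times $i$ and $j$, the path splits into good steps and at most $k$ maximal runs of bad steps. Each piece has both endpoints in $SF$, so by (ii):

* a good step changes $t$ by a bounded amount;
* a bad run, whose product $g$ is known, changes $t$ by an element of $V(g)$, up to a bounded error.

Adding these vectors, we find that $t(x_j)$ lies in one of at most $m^k$ known balls of radius $O(n)$. The claim follows from (i).

Taking expectations in (4), and using the independence of $b_-$ from the forward walk, we obtain
$$n\Delta\le H(x_n\mid b)=H(x_n\mid b_-,b)\le nH(Y_1)+n\beta\log m+\log(C'n^d).$$
Divide by $n$, let $n\to\infty$, and then let $F\uparrow G$. This gives $\Delta=0$, so $B$ is maximal. ∎

### 5.2. Proof of Theorem 6

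It remains to establish convergence and to exhibit strips for Proposition 7. This part is standard and follows [K]. In each setting, $\check\mu$ satisfies the same hypotheses as $\mu$.

**Convergence in settings 1 and 2.** We recall Furstenberg's argument [Fu]; see also [Wo]. It uses the following property:

> If $g_no\to\xi\in\partial X$ and $g_n^{-1}o\to\xi'\in\partial X$, then $g_nz\to\xi$ for every $z\in\partial X\setminus\{\xi'\}$.

In setting 1, this follows from the relation $(gz\,|\,go)_o+(z\,|\,g^{-1}o)_o=|g|+O(1)$ between Gromov products. In setting 2, fix a ray from $o$ to $z$ and a finite set $K$. For large $n$ the ray misses $g_n^{-1}K$, so $K$ does not separate $g_no$ from $g_nz$.

By compactness, $\partial X$ carries a $\mu$-stationary probability measure $\lambda$. It has no atoms, since its heaviest atoms would form a finite $\operatorname{gr}\mu$-invariant set. The measures $x_n\lambda$ form a martingale, so they converge weakly a.s.

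The semigroup $\operatorname{sgr}\mu$ is infinite, and each of its elements a.s. occurs as some $x_i^{-1}x_j$ with $0\le i<j$. So $(x_no)$ is unbounded and has a limit point $\xi\in\partial X$. For any such $\xi$, the property above, applied along a subsequence, gives $\lim x_n\lambda=\delta_\xi$. Hence $\xi$ is unique. There is no bounded subsequence, because no $g\lambda$ is a point mass.

Thus $x_no$ converges to a point $b\in\partial X$, whose law is $\lim\mathbf E[x_n\lambda]=\lambda$. Since $\lambda$ has no atoms, the independent points $b_-$ and $b$ are a.s. distinct. They are therefore joined by a geodesic.

**Strips in setting 1.** Let $S$ consist of those $g$ for which $go$ is within distance $r$ of some geodesic from $b_-$ to $b$. Any two such geodesics are at uniformly bounded Hausdorff distance. So Proposition 7 applies for large $r$.

**Strips in setting 2.** Let $S$ consist of those $g$ for which the ball of radius $r$ about $go$ separates $b_-$ from $b$. Every geodesic between these ends meets all such balls. For large $r$, the set $S$ is nonempty with positive probability, and Proposition 7 applies.

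**Setting 3.** We quote the same two results as [K]; the use of regular geodesics goes back to [BL].

* By [Ba89], the walk converges to $\partial X$, and its hitting measure satisfies $g_n\lambda\to\delta_\xi$ whenever $g_no\to\xi$.
* By [Ba95], the endpoint pairs of regular geodesics form a nonempty open invariant set $\mathcal R$, and each such pair is joined by a unique geodesic.

The action is cocompact, and stationarity gives $g\lambda\ll\lambda$ for every $g\in G$. So the first result shows that $\lambda$ has full support. The same holds for $\check\mu$, and hence $(b_-,b)\in\mathcal R$ with positive probability. On that event, let $S$ consist of those $g$ for which $go$ is within $\operatorname{diam}M$ of the geodesic. Otherwise let $S=\varnothing$. Proposition 7 applies.

**Setting 4.** As in [K], we quote the theorem of Guivarc'h and Raugi [GR]. Under the stated hypotheses, $x_no$ converges a.s. in the Satake–Furstenberg compactification to a point $b\in\partial X$, and $b$ is a.s. opposite to any fixed point of $\partial X$.

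So $b_-$ and $b$ are a.s. opposite, and they determine a unique maximal flat. Let $S$ consist of those $g$ for which $go$ is within distance $r$ of that flat. Proposition 7 applies for large $r$. ∎
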